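\documentclass[reqno,11pt,a4paper]{amsart}
\usepackage{amsmath,amssymb,amsthm,fullpage}
\numberwithin{equation}{section}
\newtheorem{Thm}{Theorem}[section]
\newtheorem{Lem}[Thm]{Lemma}
\newtheorem{Coro}[Thm]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}{Remark}[section]
\newcommand{\R}{\mathbb{R}}
\newcommand{\T}{\mathbb{T}}
\renewcommand{\S}{\mathbb{S}}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newcommand{\e}{\mathbf{e}}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}
\allowdisplaybreaks

\begin{document}

\title[Large solutions of the Einstein--Boltzmann system]
{Global Solutions with Large Data for the Einstein--Boltzmann System in Gowdy Symmetry}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Global existence for large cosmological data with Gowdy symmetry is classical in vacuum and for collisionless matter. We prove it for a gas with collisions. For every smooth Gowdy symmetric datum on $\T^3$ and every cosmological constant $\Lambda\ge0$, the Einstein--Boltzmann system has a unique smooth solution for all future areal times. The cross section belongs to a class of bounded kernels that vanish at least linearly at zero relative momentum. In Minkowski space no vanishing is needed, and we obtain global smooth solutions for relativistic hard balls with arbitrary periodic data depending on one space variable. The main tools are a pointwise estimate for the relativistic gain term, derived from Carleman's representation, and a moving frame in which the gravitational force is bounded by the total energy.
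\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}
\subsection{Relativistic Boltzmann equation}
We study a gas of particles of unit rest mass, in units where the speed of light and the gravitational constant equal one. A momentum $v\in\R^3$ is identified with the four-vector $(v^0,v)$, where $v^0=\sqrt{1+|v|^2}$. We write $\hat v=v/v^0$ and $\la v,u\ra=-v^0u^0+v\cdot u$. For a colliding pair, set $g=\la v-u,v-u\ra^{1/2}$ and $s=g^2+4$. The outgoing four-momenta are
\[
v'=\frac{v+u}{2}+\frac g2\,\omega,\qquad u'=\frac{v+u}{2}-\frac g2\,\omega,
\]
where $\omega$ lies on the unit sphere $\S^2$ of the Euclidean space $(v+u)^\perp$. The scattering angle is given by $\cos\theta=\la v-u,\omega\ra/g$. The collision operator is $Q=Q^+-Q^-$, with $Q^-(f,h)=f\nu_h$ and
\[
Q^+(f,h)=\iint g\sqrt s\,\sigma(g,\theta)f(v')h(u')\,d\omega\frac{du}{u^0},\qquad
\nu_h=\iint g\sqrt s\,\sigma(g,\theta)h(u)\,d\omega\frac{du}{u^0}.
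\]
We assume that the cross section is measurable and that, for some $0\le a\le b$ and $C_\sigma\ge1$,
\begin{equation}\label{sigma}
0\le\sigma(g,\theta)\le C_\sigma\sigma_0(g),\qquad
\int_{\S^2}\sigma\,d\omega\ge C_\sigma^{-1}\sigma_0(g),\qquad
\sigma_0(g)=\frac{g^a}{(1+g)^b}.
\end{equation}
In Minkowski space, a distribution depending on one space variable $r\in\T=\R/\mathbb Z$ obeys
\begin{equation}\label{flat}
\partial_tf+\hat v_1\partial_rf=\frac1{v^0}Q(f,f).
\end{equation}

\subsection{Spacetime and Symmetry}
A Gowdy metric on $[t_0,T)\times\T^3$, $t_0>0$, has in areal coordinates the form
\begin{equation}\label{metric}
\mathbf g=-e^{2\mu}dt^2+e^{2\lambda}dr^2+t^2\big[e^P(dx_2+A\,dx_3)^2+e^{-P}dx_3^2\big],
\end{equation}
where $\lambda,\mu,P,A$ are functions of $(t,r)$. The fields $P$ and $A$ describe the two polarizations of gravitational waves. We measure momenta in the orthonormal coframe given by the four squares in \eqref{metric}, and we require $f=f(t,r,v)$ to be even in $\zeta=v_2+iv_3$. Put
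\begin{gather*}
c=e^{\mu-\lambda},\qquad D=c\,\partial_r,\qquad \partial_\pm=\partial_t\pm D,\\
Z_0=P_t+ie^PA_t,\qquad Z_1=DP+ie^PDA,\qquad Z_\pm=Z_0\pm Z_1 .
\end{gather*}
The nonzero components of the energy--momentum tensor $\mathbf T$ are contained in
\[
(\rho_f,j_f,p_f,q_f,\Pi)=\int\big((v^0)^2,\ v^0v_1,\ v_1^2,\ |\zeta|^2,\ \zeta^2\big)f\,\frac{dv}{v^0}.
\]
The corresponding quantities for the waves are
\[
\rho_w=p_w=\frac{|Z_-|^2+|Z_+|^2}{64\pi e^{2\mu}},\qquad
j_w=\frac{|Z_-|^2-|Z_+|^2}{64\pi e^{2\mu}},\qquad
q_w=\frac{\re(Z_+\bar Z_-)}{16\pi e^{2\mu}}.
\]
We set $\rho=\rho_f+\rho_w$, and define $j,p,q$ in the same way. If $f\ge0$, then
\begin{equation}\label{dec}
0\le p\le\rho,\qquad |j|\le\rho,\qquad |q|\le2\rho,\qquad |\Pi|\le\rho-p\le2(\rho\pm j).
\end{equation}
The last inequality comes from $1-\hat v_1^2\le2(1\pm\hat v_1)$.

\subsection{Einstein--Boltzmann system}
Let $N=-4\pi te^{2\mu}j$ and $\beta=-4\pi te^{2\mu}(\rho_f-p_f)-\Lambda te^{2\mu}$. For the metric \eqref{metric}, the Einstein equations $\mathbf G+\Lambda\mathbf g=8\pi\mathbf T$ reduce to
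\begin{gather}
\lambda_t=4\pi te^{2\mu}\rho-\frac{1-\Lambda t^2e^{2\mu}}{2t},\qquad
\mu_t=4\pi te^{2\mu}p+\frac{1-\Lambda t^2e^{2\mu}}{2t},\label{E1}\\
\partial_\mp Z_\pm=\beta Z_\pm-\frac{Z_\mp}{t}-i(\im Z_\mp)Z_\pm+8\pi e^{2\mu}\Pi,\label{E2}\\
D\mu=N.\label{E3}
\end{gather}
This is the usual reduction; compare \cite{And99}, where the time coordinate is our $t^2$. The remaining Einstein equation, the trace along the symmetry orbits, follows from the Bianchi identity and $\operatorname{div}\mathbf T=0$. Note that \eqref{E1} gives $c_t/c=\beta+1/t$.

With the boost generators $V_i=v^0\partial_{v_i}$, the Boltzmann equation is
\begin{equation}\label{E4}
Xf=\frac{e^\mu}{v^0}Q(f,f),\qquad X=\partial_t+\hat v_1D-(\lambda_t\hat v_1+N)V_1+R.
\end{equation}
Here, with $Z_v=Z_0+\hat v_1Z_1$,
\[
R=\frac{\re(\bar Z_1\zeta^2)}{2v^0}\partial_{v_1}-\frac{v_2\partial_{v_2}+v_3\partial_{v_3}}{t}
-\frac{\re Z_v}{2}(v_2\partial_{v_2}-v_3\partial_{v_3})-(\im Z_v)\,v_2\partial_{v_3}.
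\]
The integral curves of $X$ are called characteristics. They are the timelike geodesics, parametrized by $t$.

\subsection{Notations}
\begin{enumerate}
\item We write $\|f\|_k=\sup(v^0)^k|f|$. The supremum includes $r$ when $f$ depends on $r$.
\item The transverse mass is $m_v=\sqrt{1+|\zeta|^2}$. The rapidity $y_v$ is defined by $(v^0,v_1)=m_v(\cosh y_v,\sinh y_v)$. Thus $V_1y_v=1$ and $V_1m_v=0$.
\item We set $v\wedge u=v_1u^0-v^0u_1$, so that
\[
v\wedge u=m_vm_u\sinh(y_v-y_u)=v^0u^0(\hat v_1-\hat u_1).
\]
This quantity is invariant under boosts in the first direction.
\item A distribution is called \emph{smooth} if it is $C^\infty$ and all its derivatives, including the function itself, decay faster than every power of $v^0$, uniformly in $r$ and locally uniformly in $t$.
\end{enumerate}

\subsection{Main results}
We begin with the equation without gravity.

\begin{Thm}[Minkowski problem]\label{T1}
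Assume \eqref{sigma} with $0\le a\le b$. For every smooth $f_0\ge0$ on $\T\times\R^3$, equation \eqref{flat} has a unique smooth solution $f\ge0$ on $[0,\infty)$ with $f(0)=f_0$.
\end{Thm}

\begin{remark}
The theorem covers hard balls, $\sigma=\mathrm{const}$, and a constant scattering amplitude, $\sigma=\mathrm{const}/s$.
\end{remark}

Our main result concerns the self-gravitating gas.

\begin{Thm}[Einstein--Boltzmann problem]\label{T2}
Assume \eqref{sigma} with $1\le a\le b$, and let $\Lambda\ge0$. At $t=t_0>0$, prescribe smooth data $(\lambda,\mu,P,A,P_t,A_t,f)$ satisfying the constraint \eqref{E3}, with $f\ge0$ even in $\zeta$. Then \eqref{E1}--\eqref{E4} has a unique smooth solution on $[t_0,\infty)$ with these data, and $f$ remains nonnegative and even in $\zeta$.
\end{Thm}

\begin{remark}
Nothing is assumed to be small. For example, \eqref{E3} holds if $\mu$ is constant, $P_t=A_t=0$ and $j_f=0$, whatever $\lambda$, $P$, $A$ and the size of $f$ may be.
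\end{remark}

\begin{remark}
An admissible cross section is $\sigma=g^2/(1+g^2/M^2)$, the quadratic law of weak interactions saturated at an energy $M$. The condition $a\ge1$ excludes hard balls from Theorem \ref{T2}. It is used only in Lemma \ref{flux}, and the coupled problem with $a<1$ is left open. We do not address late-time asymptotics or geodesic completeness.
\end{remark}

For the relativistic Boltzmann equation in Minkowski space, Dudy\'nski--Ekiel-Je\.zewska \cite{DE} constructed renormalized solutions for large data, without uniqueness. Unique global solutions are known near equilibrium \cite{GS93,Str}, near vacuum \cite{Gla,HLPZ}, and for large amplitudes under an integral smallness condition \cite{Wan}. For the spatially homogeneous equation, Jang--Strain--Yun \cite{JSY} proved pointwise bounds by means of a relativistic Carleman representation.

For Gowdy spacetimes, global existence in areal time is due to Moncrief \cite{Mon} in vacuum and to Andr\'easson \cite{And99} for Vlasov matter; see \cite{Rein,ARR} for surface symmetry. With collisions, local existence goes back to Bancel--Choquet-Bruhat \cite{BCB}, see also \cite{LR}, and global solutions have been built in spatially homogeneous classes, for instance in \cite{LN}. We refer to the survey \cite{And11}. To our knowledge, Theorem \ref{T2} is the first global existence theorem for the Einstein--Boltzmann system with large inhomogeneous data, and Theorem \ref{T1} is new as well.

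For the Newtonian equation in one space variable, the interaction functional of Bony \cite{Bon} was carried over to continuous velocities by Cercignani \cite{Cer}. It led to strong solutions for truncated kernels \cite{BCP,Wyn}. Very recently, Zhu \cite{Zhu} proved global well-posedness for hard spheres with large data. That result concerns free transport, with no force.

Our starting point is the idea of Deng--Kim--Lee \cite{DKL}. They use Carleman's representation to bound the weighted gain term pointwise by the norm to be propagated times a weaker velocity integral, and they keep the nonlinear collision frequency as a damping term. Their weaker integral is small because the relative entropy is assumed to be small. Ours is a particle flux through a geodesic, which turns out to be small on short time intervals for all data. In the Newtonian case this choice, with part of the gain absorbed by the loss, is due to Zhu \cite[Lemma 4.1]{Zhu}, and the outline of Subsections \ref{sflux} and \ref{sfinal} follows that paper.

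Two new difficulties have to be overcome. First, seen from an outgoing particle, the two incoming velocities are orthogonal in Newtonian mechanics. This is what forces one of them to contribute to the flux. In relativity they are almost parallel at high energy. We recover the missing angle from the transverse mass and the energy weight (Lemma \ref{gain}). Second, the force in \eqref{E4} is as large as the energy density, which is the quantity we are trying to bound. We remove it by a boost whose rapidity is a primitive of the energy density (Lemma \ref{frame}). The gain estimate is invariant under such boosts, so the frame can vary from point to point at no cost.

\subsection{Organization of the paper}
Section \ref{prelim} contains the pointwise estimate for the gain term, the balance laws and the entropy inequality. Section \ref{local} treats local existence and continuation. In Section \ref{large} we derive the a priori bounds and prove both theorems. The balance laws are verified in Section \ref{app}.

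\section{Preliminaries}\label{prelim}
\subsection{Collision operator and pointwise estimates}
In this subsection, constants depend only on $a,b,C_\sigma$ and on the indicated parameters. Fix $v$. Any other momentum $z$ can be written as
\[
z=(1+\alpha)v+\eta n,\qquad \alpha=-\la v,z\ra-1,\qquad \eta=\sqrt{\alpha(\alpha+2)},
\]
where $n$ is a unit four-vector orthogonal to $v$. We define $\alpha',\eta',n'$ from $z'$ in the same way. Set
\[
W(\alpha)=(\alpha+2)\sigma_0(\sqrt{2\alpha}),\qquad B(\alpha)=\eta\,\sigma_0(\sqrt{2\alpha})=\alpha W(\alpha)/\eta .
\]
For the pair $(v,z)$ we have $g^2=2\alpha$ and $g\sqrt s=2\eta$. Also $B\le1+\alpha\le2v^0z^0$. Hence, for $f\ge0$,
\begin{equation}\label{nu}
C^{-1}\nu_f(v)\le\int B(\alpha)f(z)\frac{dz}{z^0}\le C\nu_f(v),\qquad \nu_f(v)\le Cv^0\|f\|_4 .
\end{equation}
Since $0\le a\le b$, we have $\sigma_0(g)\le\min(1,g)^a$ and, for $x\ge1$,
\begin{equation}\label{W}
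W(x\alpha)\le x^{1+a/2}W(\alpha)\quad(\alpha>0),\qquad W(x\alpha)\le CxB(\alpha)\quad(\alpha\ge1).
\end{equation}
We use the following form of Carleman's representation; compare \cite{JSY}.

\begin{Lem}\label{carl}
Let $d\kappa=\delta(\la z-v,z'-v\ra)\frac{dz'}{z'^0}\frac{dz}{z^0}=\kappa_z(dz')\frac{dz}{z^0}$, a measure symmetric in $z,z'$. For $f,h\ge0$,
\begin{equation}\label{rep}
Q^+(f,h)(v)\le C\iint W(\alpha+\alpha')f(z)h(z')\,d\kappa .
\end{equation}
Moreover, the following hold.
\begin{enumerate}
\item $\kappa_z=\eta^{-1}d\alpha'\,d\varphi$, where $n'$ runs over a circle with axis $n$, angular parameter $\varphi$, and radius at least $(1+\alpha')^{-1/2}$. In particular, for all $\tau>0$,
\begin{equation}\label{near}
\int_{\alpha'\le\tau\alpha}W(\alpha+\alpha')\,\kappa_z(dz')\le2\pi\tau(1+\tau)^{1+a/2}B(\alpha).
\end{equation}
\item If $k\ge4$ and $z^0<v^0/k$, then, with $C$ independent of $k$,
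\begin{equation}\label{slow}
\int W(\alpha+\alpha')\Big(\frac{v^0}{z'^0}\Big)^k\kappa_z(dz')\le\frac Ck\,B(\alpha).
\end{equation}
\end{enumerate}
\end{Lem}

\begin{proof}
In the centre of momentum frame one finds $\delta^4(v+u-z-z')\frac{dz}{z^0}\frac{dz'}{z'^0}=\frac{g}{2\sqrt s}d\omega$. Therefore
\begin{equation}\label{delta}
Q^+(f,h)(v)=\iiint2s\sigma\,f(z)h(z')\,\delta^4(v+u-z-z')\frac{du}{u^0}\frac{dz}{z^0}\frac{dz'}{z'^0}.
\end{equation}
We integrate out $u$, using $du/u^0=2\delta(\la u,u\ra+1)\mathbf 1_{u^0>0}\,d^4u$. For $u=z+z'-v$ we have $\la u,u\ra+1=2\la z-v,z'-v\ra$ and $-\la v,u\ra=1+\alpha+\alpha'$. Thus, on the support of $\kappa$, the vector $u$ is future directed and $g^2=2(\alpha+\alpha')$. This proves \eqref{rep}.

Let $d=z-v$, with spatial part $\vec d$. In any Lorentz frame, take polar angles $(\vartheta,\varphi)$ for $z'$ about $\vec d$. Then $dz'/z'^0=|z'|\,dz'^0\,d\cos\vartheta\,d\varphi$, and the argument of the delta function is $|z'||\vec d|\cos\vartheta-z'^0d^0+\alpha$. Consequently
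\begin{equation}\label{anyframe}
\kappa_z=|\vec d|^{-1}dz'^0\,d\varphi
\end{equation}
on the set of energies for which this argument can vanish.

In the rest frame of $v$ we have $|\vec d|=\eta$ and $\cos\vartheta=\alpha\alpha'/(\eta\eta')\le\sqrt{\alpha'/(\alpha'+2)}$. So $\sin^2\vartheta\ge(1+\alpha')^{-1}$. Together with \eqref{W}, this gives (1).

For (2) we work in the original frame. The hypothesis implies
\[
1+\alpha\ge v^0(z^0-|z|)\ge\frac{v^0}{2z^0}\ge2,\qquad |\vec d|\ge v^0-z^0\ge\tfrac34v^0,\qquad x:=\frac{z'^0}{v^0}\ge1-\frac1k .
\]
The four-vectors $\pi_1=v+d/2=(v+z)/2$ and $\pi_2=z'+d/2=(z'+u)/2$ are future timelike and orthogonal to $d$. Let $e_0$ be the normalized projection of $(1,0,0,0)$ on $d^\perp$. Since $\la d,d\ra=2\alpha$, we have $-\la\pi_i,e_0\ra=\pi_i^0\sqrt{2\alpha}/|\vec d|$. As $d^0<0$, it follows that
\[
\alpha'=\tfrac12\la\pi_2-\pi_1,\pi_2-\pi_1\ra\le-\la\pi_1,\pi_2\ra\le2\la\pi_1,e_0\ra\la\pi_2,e_0\ra
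\le\frac{4\alpha v^0z'^0}{|\vec d|^2}\le8\alpha x .
\]
By \eqref{W} and \eqref{anyframe}, the left side of \eqref{slow} is at most $CB(\alpha)\int_{1-1/k}^\infty x^{1-k}dx\le CB(\alpha)/k$.
\end{proof}

\begin{Coro}\label{bil}
For $k\ge4$,
\[
\|Q^\pm(f,h)/v^0\|_k\le C_k\big(\|f\|_k\|h\|_4+\|f\|_4\|h\|_k\big).
\]
If $f,h$ are Schwartz functions, so are $Q^\pm(f,h)$, and $V_iQ^\pm(f,h)=Q^\pm(V_if,h)+Q^\pm(f,V_ih)$.
\end{Coro}

\begin{proof}
The bound for $Q^-$ follows from \eqref{nu}. For $Q^+$, split \eqref{rep}. Where $z^0<v^0/k$, use $|h(z')|\le\|h\|_k(z'^0)^{-k}$ and \eqref{slow}. Where $z^0,z'^0\ge v^0/k$ and $\alpha'\le\alpha$, use the same bound for $h$ and \eqref{near} with $\tau=1$. These parts are at most $C_k(v^0)^{-k}\|h\|_k\nu_{|f|}$, and the remaining parts are symmetric. Finally, $Q^\pm(f\circ L,h\circ L)=Q^\pm(f,h)\circ L$ for every boost $L$. The bilinear bound allows us to differentiate this identity in $L$ any number of times.
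\end{proof}

We now come to the main estimate. Define the flux
\[
J_f(v)=\int|\hat z_1-\hat v_1|\,\min\Big(1,\frac{|z\wedge v|}{m_v}\Big)^af(z)\,dz .
\]

\begin{Lem}\label{gain}
There is $k_0\ge5$ with the following property. Let $k\ge k_0$, $\psi\in\R$ and $w(v)=m_v\cosh(y_v+\psi)$. Then, for all $f\ge0$ and all $v$,
\[
w(v)^kQ^+(f,f)(v)\le\|w^kf\|_{L^\infty}\Big(\frac12\nu_f(v)+C_k\,v^0J_f(v)\Big),
\]
where $C_k$ does not depend on $\psi$.
\end{Lem}

\begin{proof}
The quantities $Q^+$, $\nu_f$ and $v^0J_f$ transform as scalars under boosts in the first direction. We may therefore assume $\psi=0$, so that $w=v^0$, and normalize $\|f\|_k=1$. The four-vector $\e=m_v^{-1}(v_1,v^0,0,0)$ is a unit vector orthogonal to $v$, and
\begin{equation}\label{ne}
z\wedge v=m_v\,\eta\,\la n,\e\ra .
\end{equation}
Let $\tau,\delta\in(0,1/4)$. We say that $z$ is \emph{transversal} if
\[
|\la n,\e\ra|\ge\delta\max\big(m_v^{-1},(1+\alpha)^{-1/2}\big).
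\]
We multiply \eqref{rep} by $(v^0)^k$ and divide the integral into four parts. In each of the first three, the symmetry of $\kappa$ lets us consider only the first of the two alternatives.

\smallskip\noindent
\textbf{Case 1:} $z^0<v^0/k$ or $z'^0<v^0/k$.
By \eqref{slow} and \eqref{nu}, the contribution is at most $C\nu_f/k$. We fix $k_0$ so that this is at most $\nu_f/4$. In the remaining cases both energies are at least $v^0/k$, so that $(v^0)^kf(z')\le(v^0/z'^0)^k\le k^k$.

\smallskip\noindent
\textbf{Case 2:} $\alpha'\le\tau\alpha$ or $\alpha\le\tau\alpha'$.
By \eqref{near}, the contribution is at most $C_k\tau\nu_f$. We fix $\tau$ so that this is at most $\nu_f/8$. From now on $\tau<\alpha'/\alpha<1/\tau$.

\smallskip\noindent
\textbf{Case 3:} $z$ or $z'$ is transversal.
For transversal $z$, \eqref{ne} gives $|z\wedge v|\ge\delta\eta$ and $|z\wedge v|/m_v\ge\delta\sqrt\alpha$. Hence
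\[
B(\alpha)\le\eta\min(1,\sqrt{2\alpha})^a\le C_\delta|z\wedge v|\min(1,|z\wedge v|/m_v)^a .
\]
By \eqref{near} with $1/\tau$ in place of $\tau$, the contribution is at most $C_{k,\tau,\delta}\,v^0J_f$.

\smallskip\noindent
\textbf{Case 4:} neither $z$ nor $z'$ is transversal.
Fix $z$ and $\alpha'$. Since $|\la n,\e\ra|\le1/4$, Lemma \ref{carl}(1) shows that, after a shift of $\varphi$, we have $\la n',\e\ra=c_0+c_1\cos\varphi$ with $c_1\ge\frac12(1+\alpha')^{-1/2}$. Thus, for every $x>0$,
\begin{equation}\label{arc}
\big|\{\varphi:|\la n',\e\ra|<x\}\big|\le C\sqrt x\,(1+\alpha')^{1/4}.
\end{equation}
There are two ways in which $z'$ can fail to be transversal. The angles with $|\la n',\e\ra|<\delta(1+\alpha')^{-1/2}$ have measure at most $C\sqrt\delta$ by \eqref{arc}.

Suppose instead that $|\la n',\e\ra|<\delta/m_v$, and put $\Delta=y_{z'}-y_v$. We have
\[
\eta'\le1+\alpha'=-\la v,z'\ra\le2m_vm_{z'}\cosh\Delta .
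\]
By \eqref{ne}, $m_vm_{z'}|\sinh\Delta|<\delta\eta'$, so $|\tanh\Delta|\le1/2$ and $|\Delta|\le1$. It follows that
\[
\frac{v^0}{z'^0}\le\frac{Cm_v}{m_{z'}}\le\frac{Cm_v^2}{1+\alpha'},\qquad
\Big(\frac{v^0}{z'^0}\Big)^k\le k^k\Big(\frac{v^0}{z'^0}\Big)^{1/4}\le\frac{C_k\sqrt{m_v}}{(1+\alpha')^{1/4}} .
\]
The product of the last bound and \eqref{arc} with $x=\delta/m_v$ is $C_k\sqrt\delta$.

In both situations the integral of $(v^0)^kf(z')$ in $\varphi$ is at most $C_k\sqrt\delta$. Integrating over $\alpha'\le\alpha/\tau$ and then over $z$, we bound the contribution by $C_{k,\tau}\sqrt\delta\,\nu_f$. We finally fix $\delta$ so that this is at most $\nu_f/8$.
\end{proof}

\subsection{Balance laws and entropy}
The proof of the next lemma is a computation, given in Section \ref{app}. We write $\varepsilon=4\pi te^{\lambda+\mu}\rho$ and $dM=t^2e^\lambda\,dr\,dv$.

\begin{Lem}\label{bal}
Consider a smooth solution $(\lambda,\mu,Z_\pm,f)$ of \eqref{E1}, \eqref{E2} and \eqref{E4}. If \eqref{E3} holds at the initial time, it holds at all times. In that case
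\begin{equation}\label{energy}
\varepsilon_t-N_r=\Sigma:=4\pi e^{\lambda+\mu}\Big[\frac{\rho+p}{2}(1-\Lambda t^2e^{2\mu})-\rho-q\Big].
\end{equation}
Furthermore, if $K\cdot\nabla_v$ denotes the part of $X$ that acts on $v$, then for every function $h$,
\begin{equation}\label{liou}
t^2e^\lambda Xh=\partial_t(t^2e^\lambda h)+\partial_r(t^2e^\mu\hat v_1h)+\operatorname{div}_v(t^2e^\lambda Kh).
\end{equation}
\end{Lem}

Put $F=f(v)f(u)$, $F'=f(v')f(u')$ and
\[
d\varpi=t^2e^{\lambda+\mu}g\sqrt s\,\sigma\,d\omega\frac{dv}{v^0}\frac{du}{u^0}\,dr .
\]
By \eqref{delta}, this measure is invariant under $(v,u)\leftrightarrow(v',u')$ and under $(v,v')\leftrightarrow(u,u')$. In particular, \eqref{liou} shows that the particle number $\int f\,dM$ is constant.

\begin{Lem}\label{ent}
For a smooth solution of \eqref{E1}--\eqref{E4} with $f\ge0$, the entropy $H=\int f\log f\,dM$ satisfies
\[
H(t)+\int_{t_0}^t\!\int(\sqrt F-\sqrt{F'})^2\,d\varpi\,dt'\le H(t_0).
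\]
\end{Lem}

\begin{proof}
Let $f_\epsilon=f+\epsilon e^{-v^0}$ with $0<\epsilon<1/2$, and define $F_\epsilon,F'_\epsilon$ accordingly. On compact time intervals, $|\log f_\epsilon|\le C(|\log\epsilon|+v^0)$. By \eqref{liou} and the symmetries of $\varpi$,
\[
\frac d{dt}\int f_\epsilon\log f_\epsilon\,dM=-\frac14\int(F_\epsilon-F'_\epsilon)\log\frac{F_\epsilon}{F'_\epsilon}\,d\varpi+O(\epsilon|\log\epsilon|).
\]
Now use $(x-y)\log(x/y)\ge4(\sqrt x-\sqrt y)^2$, integrate in time, and let $\epsilon\to0$.
\end{proof}

\section{Local problem}\label{local}
\subsection{Local-in-time existence}
As in \cite{Rein}, we first leave out the constraint. We regard \eqref{E1}, \eqref{E2} and \eqref{E4} as a system for $U=(\lambda,\mu,Z_+,Z_-,f)$, where the coefficient $\lambda_t$ in $X$ stands for the right side of its equation. With $\Gamma$ ranging over $\partial_r,V_1,V_2,V_3$, set
\[
\|U\|_{l,k}=\|(\lambda,\mu,Z_+,Z_-)\|_{C^l(\T)}+\sum_{|I|\le l}\|\Gamma^If\|_k .
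\]

\begin{Lem}\label{loc}
For data as in Theorem \ref{T2}, there is a unique maximal smooth solution of \eqref{E1}--\eqref{E4}, on an interval $[t_0,T)$. The function $f$ is nonnegative and even in $\zeta$. If $T<\infty$, then $\|U(t)\|_{1,5}$ is unbounded on $[t_0,T)$.
\end{Lem}

\begin{proof}
Each component of $U$ solves a scalar transport equation whose coefficients and source contain no derivative of $U$. The moments of $f$ that occur are bounded by $C\|f\|_5$. We have $X=\partial_t+c\hat v_1\partial_r+\sum_i(K_i/v^0)V_i$, where $K_i/v^0$ is a polynomial in $\hat v$ whose coefficients are smooth functions of $t,\mu,Z_\pm$ and these moments. Moreover,
\begin{equation}\label{alg}
V_iv^0=\hat v_iv^0,\qquad V_i\hat v_j=\delta_{ij}-\hat v_i\hat v_j,\qquad [V_i,V_j]=\hat v_iV_j-\hat v_jV_i .
\end{equation}
So commuting $X$ with $(v^0)^k\Gamma^I$ costs no weight. By Corollary \ref{bil}, the collision term costs none either.

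Let $U^0$ be the datum. Define $U^{n+1}$ by solving the linear transport equations with coefficients and sources evaluated at $U^n$, except that the loss term is taken as $Q^-(f^{n+1},f^n)$. This preserves smoothness, positivity and evenness. Integration along characteristics yields
\[
\|U^{n+1}(t)\|_{1,5}\le\|U^0\|_{1,5}+\int_{t_0}^tC(\|U^n\|_{1,5})\big(1+\|U^{n+1}\|_{1,5}\big)dt'
\]
with an increasing function $C$. Hence the iterates are bounded in this norm on an interval whose length depends only on $\|U^0\|_{1,5}$, locally uniformly in $t_0>0$.

On the same interval, for $l\ge1$ and $k\ge5$,
\[
\|U^{n+1}(t)\|_{l,k}\le\|U^0\|_{l,k}+C_{l,k}\int_{t_0}^t\big(1+\|U^n\|_{l,k}+\|U^{n+1}\|_{l,k}\big)dt'.
\]
For $l=1$ this holds because the bound in Corollary \ref{bil} is linear in the norm of weight $k$. For $l\ge2$ it follows by induction, since each product in Leibniz' formula has at most one factor of order $l$. Thus all these norms are bounded uniformly in $n$.

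The differences $\Delta^n=\|U^{n+1}-U^n\|_{0,5}$ satisfy $\Delta^n(t)\le C\int_{t_0}^t(\Delta^n+\Delta^{n-1})dt'$. So the iterates converge, and by interpolation they converge in every norm. The equations then give smoothness in $t$. The same difference estimate gives uniqueness, and the lower bound on the lifespan gives the last assertion.

The constraint holds by Lemma \ref{bal}. To recover the metric, put $Z_0=(Z_++Z_-)/2$ and $Z_1=(Z_+-Z_-)/2$, and define $P,A$ from their data by $P_t+ie^PA_t=Z_0$. Subtracting the two equations \eqref{E2}, we find
\[
\partial_tZ_1=DZ_0+\frac{c_t}{c}Z_1+i(\re Z_0\im Z_1-\im Z_0\re Z_1).
\]
The function $DP+ie^PDA$ solves the same linear equation with the same datum. It therefore equals $Z_1$.
\end{proof}

\subsection{Continuation criterion}
\begin{Lem}\label{cont}
If $T<\infty$, the quantities $\sup_r(|\mu|+|Z_+|+|Z_-|)$ and $\|f\|_k$, $k\in\mathbb N$, cannot all be bounded on $[t_0,T)$.
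\end{Lem}

\begin{proof}
Suppose that they are. By \eqref{E1} and \eqref{E3}, the functions $\lambda_t,\lambda,\mu_t,\mu_r,c^{\pm1},c_t,N,\Sigma$ are bounded as well. We show that $\|U\|_{1,5}$ is bounded, which contradicts Lemma \ref{loc}.

\smallskip\noindent\textbf{(Derivatives of the waves)}
We use the device of Glassey--Schaeffer \cite{GSc}. Write $[\chi]=\int\chi(v)f\,dv$, where $\chi$ and $\nabla\chi$ grow polynomially. By \eqref{E4} and Corollary \ref{bil}, $\partial_t[\chi]+D[\hat v_1\chi]=O(1)$. Since $(1\pm\hat v_1)^{-1}\le2(v^0)^2$, we may apply this to $\chi/(1\pm\hat v_1)$ and obtain
\begin{equation}\label{GS}
D[\chi]=\mp\,\partial_\mp\Big[\frac{\chi}{1\pm\hat v_1}\Big]+O(1).
\end{equation}
The commutator of $\partial_\mp$ and $D$ is $(c_t/c)D$. Hence \eqref{E2} gives
\[
\partial_\mp DZ_\pm=8\pi e^{2\mu}D\Pi-4\pi te^{2\mu}Z_\pm D(\rho_f-p_f)+O(1+|DZ_+|+|DZ_-|).
\]
We insert \eqref{GS} in the first two terms. The factors $e^{2\mu}$ and $te^{2\mu}Z_\pm$ have bounded $\partial_\mp$ derivatives. So there are bounded functions $b_\pm$ with $\partial_\mp(DZ_\pm+b_\pm)=O(1+|DZ_+|+|DZ_-|)$. By Gr\"onwall's inequality, $DZ_\pm$ is bounded.

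\smallskip\noindent\textbf{(Derivatives of $f$)}
This step is a form of the geodesic deviation argument in \cite{Rein}. Let $Y_0=\partial_t-NV_1$ and $Y_1=D-\lambda_tV_1$, so that $X=Y_0+\hat v_1Y_1+R$. Then
\[
[Y_0,Y_1]=\frac{c_t}{c}Y_1-c\big(\partial_t(\lambda_t/c)-N_r\big)V_1 .
\]
Since $\lambda_t/c=\varepsilon-(1-\Lambda t^2e^{2\mu})/(2tc)$, the coefficient of $V_1$ is bounded by \eqref{energy}. Using also \eqref{alg} and the bound for $DZ_\pm$, we see that the commutators of $X$ with $Y_1,V_1,V_2,V_3$ are combinations of these four fields with bounded coefficients. Each of the four obeys Leibniz' rule on $Q$. By Corollary \ref{bil}, the quantity $S=\|Y_1f\|_5+\sum_i\|V_if\|_5$ satisfies $S(t)\le C+C\int_{t_0}^tS$, so it is bounded. This bounds $\|\partial_rf\|_5$. Differentiating \eqref{E1} in $r$ then bounds $\lambda_r$.
\end{proof}

\section{Large data problem}\label{large}
Until the proof of Theorem \ref{T1}, we assume $a\ge1$, consider the solution of Lemma \ref{loc}, and suppose that $T<\infty$. Constants may depend on $T$, $\Lambda$, $\sigma$ and the data. They are uniform for $t<T$.

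\subsection{Estimates for the metric and the moving frame}
The bound for $\mu$ below follows \cite{And99,ARR}. The essential assertion is \eqref{force}.

\begin{Lem}\label{frame}
On $[t_0,T)$ we have $|\mu|+c+|Z_\pm|\le C$, $\lambda\ge-C$ and
\begin{equation}\label{vol}
\int_\T(1+|\lambda_t|)e^\lambda dr+\int v^0f\,dM\le C .
\end{equation}
There is a smooth function $\Psi(t,r)$ with $|\Psi|\le C$ such that $\xi=y_v+\Psi(t,r)$ satisfies
\begin{equation}\label{force}
|X\xi|+|X\log m_v|\le C .
\end{equation}
\end{Lem}

\begin{proof}
By \eqref{dec}, $\Sigma\le2\varepsilon/t$. Thus $\mathcal E(t)=\int_\T\varepsilon\,dr$ is bounded, by \eqref{energy}. Since $\beta\le0$, we have $c_t\le c/t$, so $c\le C$. From $\partial_t(te^{-2\mu})=\Lambda t^2-8\pi t^2p\le\Lambda t^2$ we get $\mu\ge-C$. Next,
\[
\int_\T|\mu_r|\,dr\le\mathcal E,\qquad \frac d{dt}\int_\T\mu\,dr\le\int_\T c\,\varepsilon\,dr+\frac1{2t}\le C,
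\]
and hence $\mu\le C$. It follows that $|\Sigma|\le C\varepsilon$ and $\lambda_t=c\varepsilon+O(1)$. In particular, $\lambda\ge-C$ and $|\lambda_t|e^\lambda\le C(\varepsilon+e^\lambda)$. Gr\"onwall's inequality for $\int e^\lambda dr$ now gives \eqref{vol}.

Define $\Psi$ by
\[
\Psi_r=\varepsilon-\mathcal E(t),\qquad \int_\T\Psi\,dr=0 .
\]
Then $|\Psi|\le2\mathcal E$. By \eqref{energy}, $\partial_r(\Psi_t-N)=\Sigma-\int\Sigma\,dr$ is bounded in $L^1(\T)$. The mean of $\Psi_t-N$ is bounded, because $|N|\le c\varepsilon$. Therefore
\begin{equation}\label{Psi}
\Psi_t=N+O(1),\qquad D\Psi=c\varepsilon+O(1)=\lambda_t+O(1).
\end{equation}
In particular, $\partial_\pm\Psi=\pm4\pi te^{2\mu}(\rho\mp j)+O(1)$. So $\int e^{2\mu}(\rho\mp j)\,dt\le C$ along every integral curve of $\partial_\pm$. By \eqref{dec}, $\int e^{2\mu}|\Pi|\,dt\le C$ along both families of curves. Equation \eqref{E2} and $\beta\le0$ give
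\[
\partial_\mp|Z_\pm|\le|Z_\mp|/t+8\pi e^{2\mu}|\Pi| ,
\]
and Gr\"onwall's inequality bounds $Z_\pm$.

The coefficients of $\partial_{v_2}$ and $\partial_{v_3}$ in $R$ are now $O(|\zeta|)$, so $X\log m_v=R\log m_v=O(1)$. Also $Ry_v=(Rv_1)/v^0-\hat v_1R\log m_v=O(1)$. Hence $Xy_v=-\lambda_t\hat v_1-N+O(1)$, whereas $X\Psi=\lambda_t\hat v_1+N+O(1)$ by \eqref{Psi}. Adding the two proves \eqref{force}.
\end{proof}

We have $f\log^-f\le v^0f+e^{-v^0}$. So Lemma \ref{ent} and \eqref{vol} imply
\begin{equation}\label{D}
\int f\log^+f\,dM\le C,\qquad \int_{t_0}^T\!\int(\sqrt F-\sqrt{F'})^2d\varpi\,dt\le C .
\end{equation}
Let $\mathfrak n(\ell)$ be the supremum of $\int_{I\times\R^3}f\,dM$ over all $t<T$ and all arcs $I\subset\T$ with $\int_Ie^\lambda dr\le\ell$. Separating the sets $\{v^0>x\}$ and $\{f>x\}$ from the rest, we get $\mathfrak n(\ell)\le C(x^{-1}+(\log x)^{-1}+\ell x^4)$ for all $x\ge2$. Thus
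\begin{equation}\label{nonconc}
\mathfrak n(\ell)\to0\qquad\text{as }\ell\to0 .
\end{equation}

\subsection{Flux estimate}\label{sflux}
Let $\mathcal K(t)=\int|F-F'|\,d\varpi$, so that $\int|Xf|\,dM\le\mathcal K(t)$. Fix $\ell_0\in(0,1)$ such that $\ell_0\le e^\lambda$ on $[t_0,T)\times\T$.

\begin{Lem}\label{flux}
For $0<\ell\le\ell_0$ there is a function $G_\ell(t,r,v)$ with $|G_\ell|\le\mathfrak n(\ell)$ and
\begin{equation}\label{fl}
C_1^{-1}J_f\le XG_\ell+\mathcal K(t)+C_1/\ell ,
\end{equation}
where $C_1$ does not depend on $\ell$.
\end{Lem}

\begin{proof}
We mark the point at which $G_\ell$ is evaluated by a star, and write $X_*$ for $X$ acting on it. For $r_*\le r\le r_*+1$, put
\[
x=\int_{r_*}^re^\lambda dr',\qquad \phi=\tanh\big(m_v\sinh(\xi-\xi_*)\big).
\]
Let a dot denote the time derivative when both $(r,v)$ and $(r_*,v_*)$ follow characteristics. By Lemma \ref{frame},
\[
|\dot x|\le\int_\T|\lambda_t|e^\lambda dr+2\sup e^\mu\le C,\qquad
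|\dot\phi|\le\frac{Cm_v\cosh(\xi-\xi_*)}{\cosh^2(m_v\sinh(\xi-\xi_*))}\le Cm_v\le Cv^0 .
\]
Take a smooth $\chi:[0,\infty)\to[0,1]$, supported in $[0,1)$, with $\chi(0)=1$. Set
\[
G_\ell(t,r_*,v_*)=\int_{r_*}^{r_*+1}\!\!\int\chi(x/\ell)\,\phi\,f\,t^2e^\lambda\,dv\,dr .
\]
Then $|G_\ell|\le\mathfrak n(\ell)$. By \eqref{liou},
\[
X_*G_\ell=t^2e^\mu\int(\hat v_1-\hat v_{*1})\,\phi f\,dv\,\Big|_{r=r_*}
+\int\Big[\Big(\frac{\chi'\dot x}{\ell}\phi+\chi\dot\phi\Big)f+\chi\phi\,Xf\Big]dM .
\]
By \eqref{vol}, the last integral is at most $C/\ell+\mathcal K(t)$ in absolute value. At $r=r_*$ the function $\Psi$ cancels from $\xi-\xi_*$, and $\phi=\tanh(v\wedge v_*/m_{v_*})$ has the sign of $\hat v_1-\hat v_{*1}$. Because $a\ge1$, we have $\tanh y\ge\frac12\min(1,y)^a$ for $y\ge0$. So the boundary term is at least $C^{-1}J_f(t,r_*,v_*)$.
\end{proof}

\begin{Lem}\label{count}
We have $\int_{t_0}^T\mathcal K(t)\,dt<\infty$.
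\end{Lem}

\begin{proof}
For $T'<T$, consider the finite numbers
\[
\mathsf K=\int_{t_0}^{T'}\mathcal K\,dt,\qquad
\mathsf N=\int_{t_0}^{T'}\!\!\int F\,d\varpi\,dt,\qquad
\mathsf J=\int_{t_0}^{T'}\!\!\int fJ_f\,dM\,dt .
\]
The Cauchy--Schwarz inequality and \eqref{D} give $\mathsf K\le C\sqrt{\mathsf N}$. Next, multiply \eqref{fl} with $\ell=\ell_0$ by $f$ and integrate. Since
\[
\int fXG_\ell\,dM=\frac d{dt}\int fG_\ell\,dM-\int G_\ell Xf\,dM ,
\]
we obtain $\mathsf J\le C+C\mathsf K$.

It remains to compare $\mathsf N$ with $\mathsf J$. For a pair $(v,u)$, the four-vector $(v_1+u_1,v^0+u^0,0,0)$ is orthogonal to $v+u$. Write it as $\mathfrak m\,\e_*$, with $\e_*$ a unit vector. Then
\[
\mathfrak m^2=(v^0+u^0)^2-(v_1+u_1)^2\ge\max(s,m_v^2),\qquad 2\,v\wedge u=\mathfrak m\la v-u,\e_*\ra .
\]
Let $\Theta(v,u)$ be the indicator function of $|\la v-u,\e_*\ra|\ge\delta_0g$. Where $\Theta=1$,
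\[
g\sqrt s\,\sigma_0(g)\le C_{\delta_0}|v\wedge u|\min(1,|v\wedge u|/m_v)^a ,
\]
and hence $\iint F\Theta\,d\varpi\,dt\le C_{\delta_0}\mathsf J$. A collision does not change $\e_*$, so $\Theta'=\Theta(v',u')$ is the indicator function of $|\la\omega,\e_*\ra|\ge\delta_0$. By \eqref{sigma} we can fix $\delta_0>0$ such that $\int\sigma\Theta'd\omega\ge\frac12\int\sigma\,d\omega$. Then
\[
\tfrac12\mathsf N\le\iint F\Theta'\,d\varpi\,dt=\iint F'\Theta\,d\varpi\,dt\le C\mathsf J+\mathsf K\le C+C\sqrt{\mathsf N}.
\]
Thus $\mathsf N$ and $\mathsf K$ are bounded independently of $T'$.
\end{proof}

\subsection{Nonlinear weighted estimate}\label{sfinal}
\begin{Lem}\label{Linf}
For every $k$, the norm $\|f(t)\|_k$ is bounded on $[t_0,T)$.
\end{Lem}

\begin{proof}
We may assume $k\ge k_0$. Let $w=m_v\cosh\xi$ and $h=w^kf$. By Lemma \ref{frame}, $w$ is comparable to $v^0$ and $|X\log w|\le C$. The function $L(t)=\sup_{r,v}h$ is bounded on compact subintervals of $[t_0,T)$. At each $(t,r)$ we apply Lemma \ref{gain} with $\psi=\Psi(t,r)$. With $\bar\nu=e^\mu\nu_f/v^0\ge0$, this gives
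\begin{equation}\label{h}
Xh+\bar\nu h\le L(t)\Big(\frac{\bar\nu}{2}+C_2(1+J_f)\Big).
\end{equation}
Let $t_1<t<T$. Integrating \eqref{fl} along any characteristic, we find
\[
\int_{t_1}^tJ_f\,dt'\le C_1\Big(2\mathfrak n(\ell)+\int_{t_1}^T\mathcal K\,dt'+\frac{C_1(T-t_1)}{\ell}\Big).
\]
We first take $\ell$ small, using \eqref{nonconc}, and then take $t_1$ close to $T$, using Lemma \ref{count}. In this way $C_2\int_{t_1}^t(1+J_f)\,dt'\le1/4$ for all characteristics and all $t\in(t_1,T)$.

Put $\bar L(t)=\sup_{[t_1,t]}L$. Along a characteristic, $\int_{t_1}^t\bar\nu(t')\exp(-\int_{t'}^t\bar\nu)\,dt'\le1$. So Duhamel's formula for \eqref{h} yields
\[
\bar L(t)\le L(t_1)+\tfrac12\bar L(t)+\tfrac14\bar L(t).
\]
Hence $L\le4L(t_1)$ on $[t_1,T)$.
\end{proof}

\subsection{Proof of the main theorems}
\begin{proof}[\textbf{Proof of Theorem \ref{T2}}]
Lemma \ref{loc} gives a unique maximal solution. If $T<\infty$, Lemmas \ref{frame} and \ref{Linf} bound all the quantities in Lemma \ref{cont}, which is impossible. Therefore $T=\infty$.
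\end{proof}

\begin{proof}[\textbf{Proof of Theorem \ref{T1}}]
We repeat the argument with $t_0=0$, $U=f$ and $X=\partial_t+\hat v_1\partial_r$, replacing the factors $t^2$, $e^\lambda$ and $e^\mu$ by $1$. The iteration in Lemma \ref{loc}, Lemma \ref{ent}, and the second step of Lemma \ref{cont} with $Y_1=\partial_r$ apply as they stand. The energy $\int v^0f\,dM$ is conserved, and \eqref{force} holds with $\Psi=0$. Hence \eqref{D} and \eqref{nonconc} hold.

In Lemma \ref{flux} we now take $\phi=\operatorname{sgn}(\hat v_1-\hat v_{*1})$. Momenta are constant along characteristics, so $\dot\phi=0$, and no derivative in $v$ or $v_*$ occurs. The boundary term becomes $\int|\hat v_1-\hat v_{*1}|f\,dv$, which dominates $J_f$ for every $a\ge0$. Thus \eqref{fl} holds. Lemmas \ref{gain}, \ref{count} and \ref{Linf} make no other use of $a\ge1$, and we conclude as before that $T=\infty$.
\end{proof}

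\section{Appendix}\label{app}
\begin{proof}[\textbf{Proof of Lemma \ref{bal}}]
The terms of $R$ that contain $Z_0$ or $Z_1$ form a divergence-free field. Indeed, the $\partial_{v_1}$ term contributes $-v_1\re(\bar Z_1\zeta^2)/(2(v^0)^3)$, and the dependence of $Z_v$ on $v_2,v_3$ contributes the opposite. Therefore
\[
\operatorname{div}_vK=-\lambda_t-N\hat v_1-2/t .
\]
This gives \eqref{liou} whenever \eqref{E3} holds. Next,
\[
Xv^0=-(\lambda_t\hat v_1+N)v_1-\frac{|\zeta|^2}{tv^0}-\frac{\re(\bar Z_0\zeta^2)}{2v^0},\qquad
Xv_1=-\lambda_tv_1-Nv^0+\frac{\re(\bar Z_1\zeta^2)}{2v^0}.
\]
Testing \eqref{E4} with the collision invariants $v^0$ and $v_1$, we obtain
\begin{align*}
\partial_t\rho_f+Dj_f+2Nj_f+\lambda_t(\rho_f+p_f)+(2\rho_f+q_f)/t&=-\tfrac12\re(\bar Z_0\Pi),\\
\partial_tj_f+Dp_f+2(\lambda_t+1/t)j_f+N(\rho_f+p_f)&=\tfrac12\re(\bar Z_1\Pi).
\end{align*}
On the other hand, \eqref{E2} gives
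\[
\partial_\mp|Z_\pm|^2=2\beta|Z_\pm|^2-\frac2t\re(Z_+\bar Z_-)+16\pi e^{2\mu}\re(\bar Z_\pm\Pi).
\]
We add and subtract these two identities and use $\beta=\mu_t-\lambda_t-1/t$. The result is that $\rho_w,j_w,p_w,q_w$ satisfy the same two laws as the moments of $f$, with $D\mu$ in place of $N$ and with the opposite right sides. Writing $\mathcal C=D\mu-N$, we arrive at
\begin{align}
\rho_t+Dj+2(D\mu)j+\lambda_t(\rho+p)+(2\rho+q)/t&=2\mathcal Cj_f,\label{A1}\\
j_t+Dp+2(\lambda_t+1/t)j+(D\mu)(\rho+p)&=\mathcal C(\rho_f+p_f).\label{A2}
\end{align}
Now $\mathcal C/c=\mu_r+4\pi te^{\lambda+\mu}j$, and \eqref{E1} gives $\mu_{rt}=4\pi te^{2\mu}(p_r+2\mu_rp)-\Lambda te^{2\mu}\mu_r$. Combining this with \eqref{A2}, we find
\[
\partial_t(\mathcal C/c)=\big(\beta+4\pi te^{2\mu}(\rho_f+p_f)\big)\,\mathcal C/c .
\]
So $\mathcal C$ vanishes for all time if it vanishes initially. In that case \eqref{A1} becomes
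\[
\varepsilon_t-N_r=4\pi e^{\lambda+\mu}\big[t(\mu_t\rho-\lambda_tp)-\rho-q\big].
\]
By \eqref{E1}, $t(\mu_t\rho-\lambda_tp)=\frac12(\rho+p)(1-\Lambda t^2e^{2\mu})$, which proves \eqref{energy}.
\end{proof}

\end{document}
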